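\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\saw}{\mathrm{SAW}}
\newcommand{\psaw}{\mathsf{W}}
\newcommand{\cF}{\mathcal{F}}

\title[The closing probability via entropy]{Self-avoiding polygons and walks: \\ the closing probability via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $d \geq 2$, let $\pi_n$ be the probability that a uniformly chosen $n$-step self-avoiding walk in $\Z^d$ ends at a neighbour of its starting point. We prove that $\pi_N + \cdots + \pi_{2N-1} = O(\log N)$, so that $\pi_n \leq n^{-1+o(1)}$ on a set of odd $n$ of density one. In dimensions two, three and four, the best exponents previously known were Hammond's: $1/2$ in general, and $4/7$ on a set of positive upper density when $d=2$. We also sharpen the bound $n^{-1/2+o(1)}$, valid at every length, to $O\big(n^{-1/2} (\log n)^{1/2}\big)$. Both results come from an inequality between polygon and walk numbers, which is proved by estimating the entropy of a polygon of random length.
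\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A long polymer in dilute solution may be modelled, following Orr and Flory \cite{Orr,Flory}, by a lattice path that never revisits a site. The two ends of such a path are expected to lie far apart. Below five dimensions, however, it is difficult even to give good bounds on the chance that they are adjacent. General accounts of the model may be found in \cite{MS,BDGS}.

\subsection{The model and the main result}

Fix $d \geq 2$. A \emph{self-avoiding walk} of length $n$ is a sequence $\gamma_0, \ldots, \gamma_n$ of distinct points of $\Z^d$ in which consecutive terms are nearest neighbours. Write $\saw_n$ for the set of these with $\gamma_0 = 0$, and $c_n$ for its cardinality. Let $\Gamma$ have the uniform law $\psaw_n$ on $\saw_n$. For $n \geq 2$, a walk \emph{closes} if $\gamma_n$ and $\gamma_0$ are neighbours, and the \emph{closing probability} is
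$$
\pi_n = \psaw_n \big( \Gamma \text{ closes} \big) \, .
$$
By parity, $\pi_n = 0$ when $n$ is even.

\begin{definition}
A \emph{polygon} of length $m$ is the edge set of a cycle with $m$ vertices in the nearest-neighbour graph on $\Z^d$. The number of translation classes of polygons of length $m$ is $p_m$. Thus $p_m = 0$ unless $m$ is even and at least four.
\end{definition}

Duminil-Copin, Glazman, Hammond and Manolescu \cite{DGHM} proved that $\pi_n \leq n^{-1/4+o(1)}$, and Hammond \cite{HamPattern} improved this to $\pi_n \leq n^{-1/2+o(1)}$. Our main result doubles the latter exponent for almost all $n$, and sharpens the bound for all $n$.

\begin{theorem}\label{t.main}
Let $d \geq 2$.
\begin{enumerate}
\item For every integer $N \geq 2$,
$$
\sum_{n=N}^{2N-1} \pi_n \, \leq \, 25 \, d \, \log (3dN) \, .
$$
\item There is a constant $C = C(d)$ such that, for every $n \geq 2$,
$$
\pi_n \, \leq \, C \, n^{-1/2} (\log n)^{1/2} \, .
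$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.density}
Let $d \geq 2$.
\begin{enumerate}
\item If $\omega(n) \to \infty$, however slowly, then
$$
\pi_n \leq \omega(n) \, \frac{\log n}{n}
$$
on a set of density one in the odd integers.
\item For each $\alpha \in (0,1)$, the number of $n \leq N$ for which $\pi_n > n^{-\alpha}$ is $O(N^{\alpha} \log N)$.
\end{enumerate}
\end{corollary}

We do not show that the exceptional sets in the corollary are finite. Thus the exponent that is proved at \emph{every} length remains $1/2$. The obstacle is described at the end of Section~\ref{s.pattern}.

\subsection{An inequality between polygon and walk numbers}

A polygon of length $n+1$ can be opened into a closing walk in $2(n+1)$ ways, whence the standard identity
\begin{equation}\label{e.identity}
\pi_n = \frac{2(n+1) \, p_{n+1}}{c_n} \, .
\end{equation}
Theorem~\ref{t.main} will be derived from the next result, in which a single walk number controls the polygon numbers of all greater lengths at once.

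\begin{theorem}\label{t.kraft}
For every $d \geq 2$ and every integer $k \geq 1$,
$$
\sum_{m > k} 2 m \, p_m \, c_k^{-m/k} \, \leq \, 1 \, .
$$
\end{theorem}

The term $m = k+1$ of this sum equals $\pi_k \, c_k^{-1/k}$, which is of the order of $\pi_k$. Our task will be to show that many other terms may also be compared with closing probabilities.

\subsection{The snake method and polygon joining}

The bounds of \cite{DGHM,HamPattern} are proved by what Hammond calls the snake method. It compares polygons whose lengths differ by about $n^{1/2}$, using the fluctuation in the number of local patterns. The same method, combined with Madras' polygon joining \cite{Madras}, shows when $d=2$ that $\pi_n \leq n^{-4/7+\eps}$ on a set of odd $n$ of upper density at least $1/1250$, for each $\eps > 0$ \cite{HamJoin}. To our knowledge, this was the only unconditional result with an exponent above $1/2$ in $\Z^2$, $\Z^3$ or $\Z^4$. Corollary~\ref{c.density} raises the exponent to one and the density to one, and it holds in every dimension.

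Let $\mu = \lim_n c_n^{1/n}$ be the connective constant. Polygon joining alone gives $p_m \leq m^{-3/2+o(1)} \mu^m$ for almost all even $m$ when $d=2$ \cite{HamCount}, and this yields the closing exponent $1/2$ again. For a variant model in which each edge may be used three times, it yields the exponent $1 - 1/d$ for almost all lengths \cite{HamCount,HamCJC}.

\subsection{Conjectured exponents}

It is believed that $p_m = m^{-\theta+o(1)} \mu^m$ for even $m$ and that $c_n = n^{\xi+o(1)} \mu^n$. If so, then $\pi_n = n^{1-\theta-\xi+o(1)}$ for odd $n$, and Corollary~\ref{c.density} shows that
$$
\theta + \xi \geq 2 \qquad \text{for all } d \geq 2 \, .
$$
Under the same hypothesis, the earlier lower bounds were $3/2$ in general \cite{HamPattern} and $5/3$ when $d=2$ \cite{HamCJC}. The values predicted in the plane are $\theta = 5/2$ and $\xi = 11/32$ \cite{Nienhuis}, corresponding to $\pi_n = n^{-59/32+o(1)}$, so our bound is not expected to be sharp. It does show that, for typical $n$, planar self-avoiding walk is no more likely to close than simple random walk is, up to a factor $n^{o(1)}$.

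\subsection{High dimensions and other recent results}

When $d \geq 5$, the lace expansion gives more than we prove here: Hara and Slade \cite[Theorem 1.3]{HS} show that $\sum_n n^{a} \pi_n < \infty$ for $a < d/2-1$. The interest of Theorem~\ref{t.main} therefore lies in dimensions two, three and four.

New upper bounds on $c_n$ appear in the preprints \cite{APPP,Lu}; in view of (\ref{e.identity}), these do not bound $\pi_n$ from above. Tail exponents for critical polygons on the honeycomb lattice have been announced in \cite{OAI}. We use none of these three works.

\subsection{Structure of the paper}

Section~\ref{s.general} collects notation and classical facts. Section~\ref{s.method} proves Theorem~\ref{t.kraft} as a case of a statement about words in a finite alphabet. The first part of Theorem~\ref{t.main} and Corollary~\ref{c.density} are deduced in Section~\ref{s.typical}, and the second part in Section~\ref{s.pattern}.

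\section{Some preliminaries}\label{s.general}

\subsection{Words and loops}

A \emph{word} is a finite sequence $x = (x_1, \ldots, x_m)$ of letters from a finite alphabet. Its length is $|x| = m$. We write $x_{[i,j]} = (x_i, \ldots, x_j)$, which is empty if $j < i$. The words $x_{[1,j]}$ are the \emph{prefixes} of $x$, and the \emph{cyclic shift} of $x$ is $\sigma x = (x_2, \ldots, x_m, x_1)$. A set of words is \emph{prefix-free} if none of its members is a prefix of another.

Let $e_1, \ldots, e_d$ be the coordinate unit vectors. A \emph{loop} is a word $x$ of length $m \geq 4$ in the alphabet $\{ \pm e_1, \ldots, \pm e_d \}$ whose partial sums $s_j = x_1 + \cdots + x_j$ are distinct for $0 \leq j \leq m-1$ and satisfy $s_m = s_0 = 0$.

\begin{lemma}\label{l.loops}
Loops have the following properties.
\begin{enumerate}
\item There are $2m p_m$ loops of length $m$.
\item The cyclic shift of a loop is a loop.
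\item The set of all loops is prefix-free.
\item The loops of length greater than $k$ have, between them, at most $c_k$ distinct prefixes of length $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
A loop lists the steps of a polygon that has been given a starting vertex and an orientation, and it determines these data up to translation. No polygon is fixed by a non-zero translation, so each translation class gives exactly $2m$ loops. This is (1). The cyclic shift moves the starting vertex by one step, which gives (2). A non-empty proper prefix of a loop has non-zero sum, which gives (3). Finally, $(s_0, \ldots, s_k) \in \saw_k$ when $k < m$, which gives (4).
\end{proof}

\subsection{Entropy}

Logarithms are natural. For random variables $X$ and $Y$ taking finitely many values, $H(X) = - \sum_x \PP(X=x) \log \PP(X=x)$ is the entropy of $X$, and $H(X \mid Y)$ is the mean entropy of the conditional law of $X$ given $Y$. We use three facts from \cite[Chapter 2]{CT}:
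\begin{itemize}
\item $H(X) \leq \log K$ if $X$ takes at most $K$ values;
\item $H(X \mid Y, Y') \leq H(X \mid Y)$;
\item the chain rule, $H(X,Y) = H(Y) + H(X \mid Y)$.
\end{itemize}

\subsection{Classical bounds}

\begin{lemma}\label{l.classic}
Let $d \geq 2$.
\begin{enumerate}
\item For $n \geq 1$, we have $1 \leq \mu^n \leq c_n \leq (2d)^n$.
\item For $m \geq 1$, we have $p_m \leq (d-1) \mu^m$.
\item There exist $a \in (0,1)$ and $\mu' \in (0,\mu)$ such that, for all large $n$, at most $(\mu')^n$ elements of $\saw_n$ take the consecutive steps $e_2, e_1, -e_2$ on fewer than $2an$ occasions.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2), see \cite[Sections 1.2 and 3.2]{MS}. Part (3) is Kesten's pattern theorem, \cite[Theorem 1]{Kesten} or \cite[Theorem 7.2.3]{MS}. That theorem applies to any pattern that can occur arbitrarily often in a self-avoiding walk, as ours does when the steps $e_2, e_1, -e_2, e_1$ are repeated periodically.
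\end{proof}

\section{The entropy method: general elements}\label{s.method}

We choose a loop at random, with its length also random, and reveal its steps one by one. The method rests on two observations.
\begin{enumerate}
\item The length need not be revealed separately, because the loop ends when it first returns to its starting point.
\item Given that the loop has not yet ended, its law is still invariant under cyclic shift. Each step after the $k$th therefore has conditional entropy at most $k^{-1} \log c_k$.
\end{enumerate}
The whole entropy, including that due to the choice of length, is thus at most $k^{-1} \log c_k$ per step.

The first observation has a counterpart in the snake method, where a fixed walk can close a growing second walk at only boundedly many times: see \cite[Section 5]{DGHM} and \cite[Section 3]{HamPattern}. Those papers also make essential use of cyclic invariance. The information theory below is standard, namely the monotonicity of conditional entropies for stationary sequences \cite[Chapter 4]{CT} and the chain rule for a stopped sequence (compare \cite{EC}). The new point is to apply these to a mixture of polygon laws. This removes the need to compare the laws at two different lengths, which is the step that confines \cite{HamPattern} to a range of about $n^{1/2}$ lengths.

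\subsection{A general inequality for words}

When $k=1$, the next result is a case of Kraft's inequality \cite[Chapter 5]{CT}.

\begin{proposition}\label{p.words}
Let $k, K \geq 1$ be integers. Let $\cF$ be a prefix-free set of words, each of length at least $k$, that is closed under cyclic shift. Suppose that the members of $\cF$ have at most $K$ distinct prefixes of length $k$. Then
$$
\sum_{x \in \cF} K^{-|x|/k} \leq 1 \, .
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.kraft}]
By Lemma~\ref{l.loops}, we may apply Proposition~\ref{p.words} with $K = c_k$ to the set of loops of length greater than $k$.
\end{proof}

\subsection{The entropy of a word of random length}

The proof of Proposition~\ref{p.words} begins with an estimate for a single letter.

\begin{lemma}\label{l.step}
Let $i > k \geq 1$. Let $Y$ be a random word that takes finitely many values, all of length at least $i$. If $\sigma Y$ has the same law as $Y$, then
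$$
H \big( Y_i \mid Y_{[1,i-1]} \big) \leq \tfrac{1}{k} \, H \big( Y_{[1,k]} \big) \, .
$$
\end{lemma}

\begin{proof}
Let $1 \leq j \leq k$. Since $|Y| \geq i$, the word $Y_{[i-j+1,i]}$ is the prefix of length $j$ of $\sigma^{i-j} Y$. It therefore has the same law as $Y_{[1,j]}$, and
$$
H \big( Y_i \mid Y_{[1,i-1]} \big) \leq H \big( Y_i \mid Y_{[i-j+1,i-1]} \big) = H \big( Y_j \mid Y_{[1,j-1]} \big) \, .
$$
Sum over $j$ and use the chain rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.words}]
The hypotheses are preserved when all words longer than a given length are discarded. We may thus suppose that $\cF$ is finite and non-empty. Let $L$ be the greatest length of a member. Set
$$
h = \tfrac{1}{k} \log K \, , \qquad Z = \sum_{x \in \cF} e^{-h|x|} \, .
$$
We must show that $Z \leq 1$. Let $X$ be the random element of $\cF$ with $\PP(X = x) = Z^{-1} e^{-h|x|}$, and let $M = |X|$. By the definition of entropy,
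\begin{equation}\label{e.exact}
H(X) = \log Z + h \, \EE M \, .
\end{equation}

For $M < i \leq L$, set $X_i = \dagger$, where $\dagger$ is a new letter. Then $X$ and $X_{[1,L]}$ determine each other, so that
\begin{equation}\label{e.chain}
H(X) = H \big( X_{[1,k]} \big) + \sum_{i=k+1}^{L} H \big( X_i \mid X_{[1,i-1]} \big) \, .
\end{equation}
The first term on the right is at most $\log K = hk$.

Fix $i$ with $k < i \leq L$. Because $\cF$ is prefix-free, we have $M < i$ if and only if some prefix of $X_{[1,i-1]}$ belongs to $\cF$. The event $\{ M < i \}$ is thus determined by $X_{[1,i-1]}$, and on this event $X_i = \dagger$. If $Y$ has the conditional law of $X$ given $M \geq i$, it follows that
$$
H \big( X_i \mid X_{[1,i-1]} \big) = \PP (M \geq i) \, H \big( Y_i \mid Y_{[1,i-1]} \big) \, .
$$
The map $\sigma$ permutes the members of $\cF$ of each length, and members of equal length are equally likely. Hence $\sigma Y$ has the same law as $Y$. Since $Y_{[1,k]}$ takes at most $K$ values, Lemma~\ref{l.step} gives
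$$
H \big( X_i \mid X_{[1,i-1]} \big) \leq h \, \PP (M \geq i) \, .
$$
We substitute into (\ref{e.chain}) and recall that $M \geq k$, to find that
$$
H(X) \leq hk + h \sum_{i=k+1}^{L} \PP(M \geq i) = h \, \EE M \, .
$$
Comparison with (\ref{e.exact}) shows that $\log Z \leq 0$.
\end{proof}

\section{The entropy method applied at typical lengths}\label{s.typical}

To read the term $m = n+1$ in Theorem~\ref{t.kraft} as a closing probability, we need $c_k^{1/k}$ and $c_n^{1/n}$ to differ by $O(1/n)$. We arrange this by sorting the lengths into classes according to the value of $c_n^{1/n}$. Only logarithmically many classes matter, because $\pi_n$ is negligible unless $c_n \mu^{-n}$ is polynomially bounded.

\begin{proof}[Proof of Theorem~\ref{t.main}(1)]
Let $S$ be the set of integers $n \in [N,2N-1]$ with $\pi_n \geq 1/N$. The other indices contribute at most one to the sum. Set
$$
\lambda_n = \tfrac{1}{n} \log c_n - \log \mu \, ,
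$$
which is non-negative by Lemma~\ref{l.classic}(1). For $n \in S$, (\ref{e.identity}) and Lemma~\ref{l.classic} give
$$
c_n \leq N \cdot 2(n+1) \cdot (d-1) \mu^{n+1} \leq (3dN)^2 \mu^n \, ,
$$
where we used $n+1 \leq 2N$ and $\mu \leq 2d$. Thus $0 \leq 2N \lambda_n \leq 4 \log (3dN)$. The classes
$$
S_i = \big\{ n \in S : i \leq 2N \lambda_n < i+1 \big\} \, , \qquad i = 0, 1, 2, \ldots \, ,
$$
partition $S$, and at most $1 + 4 \log(3dN)$ of them are non-empty.

Take a non-empty class $S_i$, and let $k$ be its least element. Each $n \in S_i$ satisfies $\lambda_k \leq \lambda_n + 1/(2N)$, so that
$$
c_k^{(n+1)/k} \, \leq \, e^{(n+1)/(2N)} \, c_n^{(n+1)/n} \, \leq \, 2de \cdot c_n \, .
$$
Each also satisfies $n + 1 > k$. Hence, by (\ref{e.identity}) and Theorem~\ref{t.kraft},
$$
\sum_{n \in S_i} \pi_n \, \leq \, 2de \sum_{n \in S_i} 2(n+1) \, p_{n+1} \, c_k^{-(n+1)/k} \, \leq \, 2de \, .
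$$
Summing over the classes, we obtain
$$
\sum_{n=N}^{2N-1} \pi_n \, \leq \, 1 + 2de \big( 1 + 4 \log (3dN) \big) \, \leq \, 25 \, d \log (3dN) \, .
$$
The last step uses $d \geq 2$ and $3dN \geq 12$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.density}]
For $t > 0$, Theorem~\ref{t.main}(1) shows that $\pi_n > t$ for at most $25 \, d \, t^{-1} \log(3dN)$ indices $n \in [N,2N-1]$. With
$$
t = \frac{\log N}{2N} \, \inf_{n \geq N} \omega(n) \, ,
$$
we see that the bound in (1) fails for $o(N)$ of these indices. With $t = (2N)^{-\alpha}$, we see that $\pi_n > n^{-\alpha}$ for $O(N^\alpha \log N)$ of them. Both parts follow on summing over dyadic values of $N$.
\end{proof}

Theorem~\ref{t.kraft} also has a consequence for short intervals in which no index is exceptional. It will be needed in the next section.

\begin{lemma}\label{l.window}
For every $n \geq 3$,
$$
\sum_{n < m \leq n + n/\log n} p_m \, \mu^{-m} \, \leq \, \frac{2d}{n} \, c_n \, \mu^{-n} \, .
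$$
\end{lemma}

\begin{proof}
Write $u = c_n \mu^{-n} \geq 1$. The sum has at most $n$ terms, so it is at most $(d-1)n$ by Lemma~\ref{l.classic}(2). This suffices if $u \geq n^2$. If $u < n^2$, then each $m$ in the sum satisfies
$$
c_n^{m/n} = \mu^m \, u \cdot u^{(m-n)/n} \leq \mu^m \, u \cdot n^{2/\log n} = e^2 \mu^m u \, .
$$
Theorem~\ref{t.kraft} with $k = n$ then bounds the sum by $e^2 u/(2n)$, and $e^2/2 < 4 \leq 2d$.
\end{proof}

\section{The entropy method applied via pattern exchange}\label{s.pattern}

To bound a single closing probability, we show that one large term in the sum in Lemma~\ref{l.window} is followed by many comparable ones.

\begin{proposition}\label{p.persist}
There exists $\kappa = \kappa(d) > 0$ such that the following holds for all large even $m$. If $p_m \geq m^{-2} \mu^m$, then
$$
p_{m+2j} \geq \kappa \, \mu^{2j} p_m \qquad \text{for every integer } j \text{ with } 0 \leq j \leq (m/\log m)^{1/2} \, .
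$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.main}(2)]
We may suppose that $n$ is large and odd. Set $m = n+1$ and $J = (m/\log m)^{1/2}$. If $p_m < m^{-2} \mu^m$, then (\ref{e.identity}) and $c_n \geq \mu^n$ give $\pi_n \leq 2\mu/m$. Otherwise, Proposition~\ref{p.persist} applies. Since $m + 2J \leq n + n/\log n$ for large $n$, the sum in Lemma~\ref{l.window} then has at least $J$ terms of size at least $\kappa \, p_m \mu^{-m}$. Therefore
$$
\pi_n = \frac{2 m p_m}{c_n} \leq \frac{4 d \mu m}{\kappa n J} \leq \frac{8 d \mu}{\kappa} \Big( \frac{\log m}{m} \Big)^{1/2} \, . \qedhere
$$
\end{proof}

The remainder of the section proves Proposition~\ref{p.persist}. The idea of comparing lengths by exchanging two local patterns is Kesten's \cite{Kesten}; see also \cite[Section 7.3]{MS}. We give a quantitative form of it that exploits the polynomial lower bound on $p_m$.

\subsection{Sites and flips}

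For $v \in \Z^d$, let $Q_v$ be the polygon of length four with vertices $v$, $v+e_1$, $v+e_1+e_2$ and $v+e_2$. Its \emph{base} is the edge $\{ v, v+e_1 \}$.

\begin{definition}
Let $\phi$ be a polygon. A point $v \in \Z^d$ is a \emph{type I site} of $\phi$ if $\phi$ contains the base of $Q_v$ and visits neither $v+e_2$ nor $v+e_1+e_2$. It is a \emph{type II site} if $\phi$ contains the other three edges of $Q_v$ but not the base. The numbers of type I and type II sites are denoted by $A(\phi)$ and $B(\phi)$.
\end{definition}

To \emph{flip} a site $v$ of either type is to replace $\phi$ by the symmetric difference $\phi \, \Delta \, Q_v$. Flipping a type I site gives a polygon that is two edges longer, of which $v$ is a type II site. Flipping a type II site gives a polygon that is two edges shorter, of which $v$ is a type I site. The two operations are mutually inverse.

A flip at $v$ can alter the status of $w$ only if $Q_v$ and $Q_w$ share a vertex. There are nine such $w$, so
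\begin{equation}\label{e.nine}
\text{a flip changes each of $A$ and $B$ by at most nine.}
\end{equation}

From now on, polygons are counted up to translation. We write $t_+ = \max\{t,0\}$.

\begin{lemma}\label{l.flip}
Let $m$ be even, and let $j \geq 1$ be an integer with $m - 2j \geq 4$. With sums taken over the polygons of length $m$,
$$
p_{m+2j} \geq \sum_{\phi} \bigg( \frac{(A(\phi) - 9j)_+}{B(\phi) + 18j} \bigg)^{j}
\qquad \text{and} \qquad
p_{m-2j} \geq \sum_{\phi} \bigg( \frac{(B(\phi) - 9j)_+}{A(\phi) + 18j} \bigg)^{j} \, .
$$
\end{lemma}

\begin{proof}
An \emph{ascent} is a polygon of length $m$ together with a sequence of $j$ successive flips of type I sites, the whole being considered up to translation. It ends at a polygon of length $m+2j$. Give each ascent a weight equal to the reciprocal of the number of ascents that end at the same polygon. The total weight is at most $p_{m+2j}$.

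By (\ref{e.nine}), at least $(A(\phi) - 9j)_+^j$ ascents begin at $\phi$. Suppose that one of them ends at $\phi'$, so that $B(\phi') \leq B(\phi) + 9j$. Any ascent that ends at $\phi'$ is the reverse of a sequence of $j$ flips of type II sites that begins at $\phi'$. By (\ref{e.nine}) again, there are at most $(B(\phi) + 18j)^j$ such sequences. Every ascent from $\phi$ thus has weight at least $(B(\phi) + 18j)^{-j}$. This proves the first inequality, and the second follows on exchanging the roles of the two types.
\end{proof}

\subsection{Most polygons have enough type I sites}

If many polygons of length $m$ had $A/B$ appreciably below $\mu^2$, the second inequality in Lemma~\ref{l.flip} would produce too many shorter polygons. Once this is excluded, the first inequality supplies the longer polygons that we need.

\begin{proof}[Proof of Proposition~\ref{p.persist}]
Take $a$ and $\mu'$ from Lemma~\ref{l.classic}(3), and set
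$$
\ell = \big\lceil (m \log m)^{1/2} \big\rceil \, , \qquad \eps = \frac{\ell}{am} \, .
$$
Note that $\eps \to 0$ as $m \to \infty$. Call a polygon $\phi$ of length $m$ \emph{good} if
\begin{equation}\label{e.good}
B(\phi) \geq am \qquad \text{and} \qquad \frac{(B(\phi) - 9\ell)_+}{A(\phi) + 18 \ell} \leq \mu^{-2} e^{3\ell/m} \, .
\end{equation}

Suppose that $\phi$ fails the first condition. Delete one of its edges and translate, to obtain an element of $\saw_{m-1}$ from which $\phi$ can be recovered. Since $m > 4$, the occurrences of the steps $e_2, e_1, -e_2$ in this walk mark distinct type II sites of $\phi$. There are thus fewer than $am \leq 2a(m-1)$ occurrences. By Lemma~\ref{l.classic}(3), at most $(\mu')^{m-1}$ polygons fail the first condition.

Let $b$ be the number of polygons that fail the second condition. Lemma~\ref{l.classic}(2) and Lemma~\ref{l.flip} with $j = \ell$ give
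$$
(d-1) \mu^{m - 2\ell} \geq p_{m-2\ell} \geq b \, \mu^{-2\ell} e^{3\ell^2/m} \geq b \, \mu^{-2\ell} m^3 \, ,
$$
so that $b \leq (d-1) m^{-3} \mu^m$. Since $p_m \geq m^{-2} \mu^m$, at least $p_m/2$ polygons are good when $m$ is large.

Let $\phi$ be good, and abbreviate $A = A(\phi)$ and $B = B(\phi)$. Both $\ell/B$ and $\ell/m$ are at most $\eps$. For $1 \leq j \leq \ell$, (\ref{e.good}) and $\mu \geq 1$ imply that
$$
A - 9j \, \geq \, \mu^2 e^{-3\ell/m} (B - 9\ell) - 27 \ell \, \geq \, \mu^2 B (1 - 39 \eps) \, ,
$$
while $B + 18j \leq B(1 + 18\eps)$. Hence, for large $m$,
$$
\frac{A - 9j}{B + 18j} \, \geq \, \mu^2 \, \frac{1 - 39\eps}{1 + 18\eps} \, \geq \, \mu^2 e^{-60 \eps} \, .
$$
If $1 \leq j \leq (m/\log m)^{1/2}$, then $j \leq \ell$ and $j \eps \leq 2/a$. Retaining only the good polygons in the first inequality of Lemma~\ref{l.flip}, we find that
$$
p_{m+2j} \geq \tfrac{1}{2} \, e^{-120/a} \, \mu^{2j} p_m \, .
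$$
The case $j=0$ is trivial, so we may take $\kappa = \tfrac{1}{2} e^{-120/a}$.
\end{proof}

\noindent\emph{Remark.} Lemma~\ref{l.window} controls about $n/\log n$ lengths, of which the proof of Theorem~\ref{t.main}(2) uses only about $(n/\log n)^{1/2}$. If Proposition~\ref{p.persist} could be extended to all $j \leq m^{\beta}$, for some $\beta \in (1/2,1)$, the same deduction would give $\pi_n = O(n^{-\beta})$ at every length. We have not been able to prove such an extension.

\end{document}
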